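\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lva}{\langle\!\langle}
\newcommand{\rva}{\rangle\!\rangle}
\newcommand{\zz}{{\bf Z}}
\newcommand{\ff}{{\bf F}_2}
\newcommand{\an}{{\rm an}}

\begin{document}

\begin{center}
{\Large\bf Direct summands in the motives of quadrics\\
which are not upper motives of quadrics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4mm
\tableofcontents

\section{Introduction}

Let $F$ be a field of characteristic different from $2$ and $Q$ a smooth
projective quadric over $F$. The Chow motive $M(Q)$ is a direct sum of
indecomposable motives. The summand which contains the untwisted Tate
motive over the algebraic closure is called the {\it upper motive} of $Q$
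and is denoted by $U(Q)$. A.~Vishik asked whether every indecomposable
summand of $M(Q)$ is a Tate shift of $U(P)$ for some quadric $P$ over $F$
(\cite[Question 4.16]{Vi04}, \cite[Question 3.16]{Vi19}). We show that the
answer is negative. There are counterexamples given by forms of dimension
$2^{n+2}-3$ for all $n\ge 2$. The first of them is the $13$-dimensional
form
$$
\la -x,-y,xy\ra\otimes\la -a,-b,ab\ra\ \perp\ d\,\la 1,-x,-y,xy\ra
$$
over $k(x,y,a,b,d)$, where $k$ is any field of characteristic different
from $2$.

The argument for the main result (Theorem \ref{main}) has a motivic half
and a combinatorial half. In Section 2 we consider the summand which passes
through the middle of $M(Q)$. If it came from a quadric $P$, the form
defining $P$ would be smaller than the form defining $Q$, would have the
same splitting fields, and would stay anisotropic whenever the latter does.
In Section 3 we pass to a field of iterated Laurent series, where forms
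become subsets of a vector space over $\ff$, and exclude such a form by
counting.

Section 4 contains two further results. The first is the geometric version
of Theorem \ref{main}. In the example above it says that the variety of
lines on $Q$ is not stably birational to a quadric, although a summand of
$M(Q)$ starts in degree $1$. The second one uses only the counting lemma of
Section 3 and disproves the second descent conjecture of B.~Kahn and
A.~Laghribi \cite{KL}. The bound predicted by this conjecture fails for a
form of dimension $6$, and it cannot be replaced by any linear bound.

The answer to Vishik's question is positive for excellent quadrics by the
work of M.~Rost \cite{Ro}, and for binary summands over number fields by
\cite{BSZ}. Our forms are subforms of small codimension in multiples of
Pfister forms. The motives of such multiples were decomposed by Vishik
\cite{Vi98}, and M.~MacDonald \cite{Mac} treated the subforms
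$\tau\otimes\la b_1,\dots,b_{r-1}\ra\perp\la b_r\ra$, whose complement lies
in a single copy of the Pfister form $\tau$. In our examples the complement
is spread over three copies. The description of forms over iterated Laurent
series by subsets is classical. It was applied to Pfister numbers in
\cite{PST} and in \cite{HOR}, where it also gives a counterexample to a
different question of Vishik. All the general facts on motives which we
need are due to Rost and Vishik and are recalled below.

\section{The middle summand}

All forms are nondegenerate. We denote by $i_W(q)$ the Witt index of $q$,
by $q_{\an}$ its anisotropic part and, for anisotropic $q$, by $i_1(q)$ the
Witt index of $q$ over the function field $F(q)$ of its quadric. This is
the smallest positive Witt index which $q$ takes over extensions of $F$. A
form is {\it split} if its anisotropic part has dimension at most $1$. We
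write $\lva a_1,\dots,a_n\rva$ for the Pfister form
$\bigotimes_i\la 1,-a_i\ra$. The pure part $\tau'$ of a Pfister form $\tau$
is defined by $\tau=\la 1\ra\perp\tau'$.

Fix a field $k$ of characteristic different from $2$ and an integer
$n\ge 2$, and put $s=2^n$. Let
$$
\Omega=\overline{k}((x_1))\dots((x_n))((d))((a))((b))
$$
and let $F$ be any subfield of $\Omega$ which contains
$k(x_1,\dots,x_n,d,a,b)$. Put $\tau=\lva x_1,\dots,x_n\rva$ and
$\sigma=\lva a,b\rva$, and consider the form
\begin{equation}\label{defq}
q=\tau'\otimes\sigma'\perp d\,\tau
\end{equation}
of dimension $4s-3$. Let $Q$ be its quadric.

\begin{theorem}\label{main}
The form $q$ is anisotropic, and $M(Q)$ has an indecomposable direct
summand $N$ which is not isomorphic to a Tate shift of the upper motive of
any quadric over $F$.
\end{theorem}

We first locate the summand $N$ (Proposition \ref{locate}). Then we derive
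the properties which a quadric with this upper motive would have
(Proposition \ref{smaller}). Theorem \ref{minimal}, whose proof does not
involve motives, shows that they are contradictory.

Motives may be taken with coefficients in $\zz$, as in \cite{Vi04}, or in
$\zz/2$, as in \cite{Vi19}. The following facts hold in both cases (see
\cite{Ha}), and so does our proof. Denote the Tate motives by $T(i)$. Let
$P$ be the quadric of a form $p$ and let $D=\dim P=\dim p-2$. Over the
algebraic closure a summand $L$ of $M(P)$ becomes a sum of motives $T(i)$.
We denote by $\Lambda(L)$ the list of the indices $i$ which occur. The list
$\Lambda(M(P))$ consists of $0,1,\dots,D$, each taken once, except that
$D/2$ is taken twice when $D$ is even.

\begin{itemize}
\item[(M1)] The decomposition of $M(P)$ into indecomposable summands is
unique up to isomorphism. For every summand $L$ there is a dual summand,
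whose list is $D-\Lambda(L)$ (\cite[Sections 3, 4]{Vi04}).

\item[(M2)] If $i_W(p)=j$ and $P'$ is the (possibly empty) quadric of
$p_{\an}$, then
$$
M(P)\cong M(P')(j)\oplus\bigoplus_{0\le i<j}\big(T(i)\oplus T(D-i)\big),
$$
and $M(P')$ has no Tate summands (\cite{Ro}, \cite[Section 2]{Vi04}).

\item[(M3)] If $p$ is anisotropic, then
$\bigoplus_{0\le i<i_1(p)}U(P)(i)$ is a summand of $M(P)$, and the largest
element of $\Lambda(U(P))$ is $D+1-i_1(p)$. Two anisotropic quadrics, each
of which is isotropic over the function field of the other, have isomorphic
upper motives (\cite[Sections 3, 4]{Vi04}).

\item[(M4)] If $p$ is anisotropic and $2^l<\dim p\le 2^{l+1}$, then
$2^l-1\in\Lambda(U(P))$. This is a special case of the theorem on excellent
connections \cite{Vi11}.
\end{itemize}

Suppose that $D$ is odd. Then the lists of the indecomposable summands form
a partition of $\{0,\dots,D\}$, which is invariant under $i\mapsto D-i$.
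Call two indices {\it connected} if they lie in the same part. An extension
of the base field can only refine the partition. Hence (M1), (M2) and (M4)
give the following statement.

\begin{lemma}\label{odd}
Let $p$ be a form of odd dimension and $E/F$ a field extension.

{\rm (1)} If $L$ is a summand of $M(P)$, $i\in\Lambda(L)$ and $i<D/2$, then
$T(i)$ is a summand of $L_E$ if and only if $i_W(p_E)>i$.

{\rm (2)} If $i_W(p_E)=j$ and $2^l<\dim(p_E)_{\an}\le 2^{l+1}$, then $j$
and $j+2^l-1$ are connected over $F$.
\end{lemma}

To compute Witt indices we use the following observation. A finite
extension $E$ of $\Omega$ is a henselian valued field whose residue field
is algebraically closed of characteristic different from $2$. All its
units, in particular $-1$, are squares. Elements of different square
classes therefore have different values modulo $2$, and it follows that
\begin{equation}\label{springer}
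\begin{array}{c}
\mbox{a diagonal form over $E$ is anisotropic if and only if}\\
\mbox{its entries lie in pairwise different square classes.}
\end{array}
\end{equation}
We also need the forms
$$
\varphi=\tau\otimes(\sigma'\perp\la d\ra)=q\perp\sigma',\qquad
\pi=\tau\otimes\lva d\rva
$$
of dimensions $4s$ and $2s$. In the Witt ring of $F$ we have
\begin{equation}\label{witt}
\varphi=\tau\sigma-\pi,\qquad q=\tau\sigma-\pi-\sigma+\la 1\ra .
\end{equation}

\begin{lemma}\label{table}
The forms $q$ and $\varphi$ are anisotropic over $\Omega$, and $q$ is
anisotropic over $\Omega(\sqrt d)$. The anisotropic part of $q$ has
dimension $3$ over $\Omega(\sqrt{x_1})$ and dimension $2s-1$ over
$\Omega(\sqrt a)$. The anisotropic part of $\varphi$ over $\Omega(\sqrt a)$
has dimension $2s$.
\end{lemma}

\begin{proof}
Up to sign, the entries of $\varphi$ are the monomials $va$, $vb$, $vab$,
$vd$, where $v$ runs through the square-free monomials in $x_1,\dots,x_n$.
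The entries of $q$ are among them. They lie in different square classes,
even after $\sqrt d$ is adjoined, so (\ref{springer}) gives the first
assertion. Over $\Omega(\sqrt{x_1})$ the forms $\tau$ and $\pi$ are
hyperbolic, and $q$ is Witt equivalent to $-\sigma'$ by (\ref{witt}). Over
$\Omega(\sqrt a)$ the form $\sigma$ is hyperbolic, and $q$ and $\varphi$
are Witt equivalent to $-\pi'$ and $-\pi$. These three forms are
anisotropic over the respective fields by (\ref{springer}).
\end{proof}

\begin{lemma}\label{first}
Let $\Phi$ be the quadric of $\varphi$. Then $U(Q)\cong U(\Phi)$,
$i_1(\varphi)=s$ and $i_1(q)=s-3$.
\end{lemma}

\begin{proof}
Write $\varphi=\tau\otimes\la c_1,\dots,c_4\ra$ and let $E=F(\varphi)$. We
recall the standard proof that $i_W(\varphi_E)\ge s$. If $\tau_E$ is
isotropic, then $\varphi_E$ is hyperbolic. Otherwise choose vectors $v_i$,
not all zero, with $\sum c_i\tau(v_i)=0$. Nonzero values of a Pfister form
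are similarity factors, so we may replace $c_i$ by $c_i\tau(v_i)$ whenever
$v_i\ne 0$. This presents $\varphi_E$ as the product of $\tau_E$ and an
isotropic form, and the inequality follows. By Lemma \ref{table} the Witt
index of $\varphi$ over $\Omega(\sqrt a)$ is $s$. Thus $i_1(\varphi)=s$.

The subform $q$ has codimension $3<s$ in $\varphi$, so it is isotropic over
$F(\varphi)$. Clearly $\varphi$ is isotropic over $F(q)$. By (M3) the upper
motives are isomorphic, and comparing the largest elements of their lists
we get $\dim q-i_1(q)=\dim\varphi-i_1(\varphi)$.
\end{proof}

The quadric $Q$ has dimension $4s-5$, so its two middle indices are $2s-3$
and $2s-2$. Define $N$ as the indecomposable summand of $M(Q)$ such that
$2s-3\in\Lambda(N)$.

\begin{proposition}\label{locate}
The smallest element of $\Lambda(N)$ is $s-3$ and the largest one is
$3s-2$.
\end{proposition}

\begin{proof}
By Lemmas \ref{table} and \ref{first}, the anisotropic part of $q$ has
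dimensions $3$, $2s-1$ and $2s+3$ over suitable extensions of $F$. The
corresponding Witt indices are $2s-3$, $s-1$ and $s-3$. Lemma \ref{odd}(2)
shows that each of the pairs
$$
(2s-3,\ 2s-2),\qquad (s-1,\ 2s-2),\qquad (s-3,\ 3s-4)
$$
is connected. Because of the first pair, $\Lambda(N)$ is invariant under
the reflection $i\mapsto 4s-5-i$. Because of the second one it contains
$s-1$, and hence its reflection $3s-4$. Because of the third one it
contains $s-3$.

Suppose that $\Lambda(N)$ contains an index $i<s-3=i_1(q)$. Then
$N\cong U(Q)(i)\cong U(\Phi)(i)$ by (M1), (M3) and Lemma \ref{first}. Hence
$\Lambda(U(\Phi))$ contains the consecutive numbers $2s-3-i$ and $2s-2-i$.
Since $i_1(\varphi)\ge 2$, the motive $U(\Phi)\oplus U(\Phi)(1)$ is a
summand of $M(\Phi)$, and its list contains $2s-2-i$ twice. But
$\dim\Phi=4s-2$, so the only repeated index in $\Lambda(M(\Phi))$ is
$2s-1$. This contradiction shows that the smallest element is $s-3$. The
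largest one is its reflection.
\end{proof}

\begin{proposition}\label{smaller}
Suppose that $N$ is a Tate shift of the upper motive of a quadric over $F$.
Then there is a form $p$ over $F$ of dimension $2s+3$ such that for every
extension $E/F$

{\rm (1)} $p_E$ is isotropic if and only if $i_W(q_E)>s-3$;

{\rm (2)} $p_E$ is split if and only if $q_E$ is split.
\end{proposition}

\begin{proof}
Let $N\cong U(P)(j)$, where $P$ is the quadric of a form $p$. By
Proposition \ref{locate} we have $j=s-3$, and the largest element of
$\Lambda(U(P))$ is $2s+1$. In particular $U(P)$ is not a Tate motive, so
$p$ is anisotropic. By (M3) we have $\dim p-i_1(p)=2s+2$. A subform of
codimension $i_1(p)-1$ in $p$ is isotropic over $F(p)$, and therefore has
the same upper motive. Replacing $p$ by such a subform we obtain
$\dim p=2s+3$.

The list $\Lambda(U(P))$ contains $0$ and $s$, which correspond to the
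elements $s-3$ and $2s-3$ of $\Lambda(N)$. For $i=0$ and $i=s$ apply Lemma
\ref{odd}(1) to the summand $U(P)$ of $M(P)$ and to the summand $N$ of
$M(Q)$. We get
$$
i_W(p_E)>i\quad\Longleftrightarrow\quad i_W(q_E)>i+s-3 .
$$
For $i=0$ this is (1). For $i=s$ it is (2), because the split forms of
dimensions $2s+3$ and $4s-3$ have Witt indices $s+1$ and $2s-2$.
\end{proof}

Since $s\ge 4$, we have $2s+3<4s-3$. Theorem \ref{main} therefore follows
from Lemma \ref{table}, Proposition \ref{smaller} and Theorem \ref{minimal}
below.

\section{Reduction to subsets of a vector space over $\ff$}

It remains to show that the form (\ref{defq}) is minimal in the following
sense.

\begin{theorem}\label{minimal}
Let $p$ be a form of odd dimension over $F$. Assume that for every
extension $E/F$

{\rm (1)} if $q_E$ is anisotropic, then $p_E$ is anisotropic;

{\rm (2)} $p_E$ is split if and only if $q_E$ is split.

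\noindent
Then $\dim p\ge 4s-3$.
\end{theorem}

Only quadratic and biquadratic extensions of $\Omega$ will be used. In the
next lemma $\Omega$ may be a field of iterated Laurent series over
$\overline{k}$ in any finite number of variables. The group
$\Gamma=\Omega^*/\Omega^{*2}$, which we write additively, is a vector space
over $\ff$ with the variables as a basis. For a subspace $H\subset\Gamma$
denote by $\Omega_H$ the extension obtained by adjoining the square roots
of the elements of $H$. For a form $\psi$ over a subfield of $\Omega$
choose a diagonalization, and let $\chi_\psi(\gamma)\in\ff$ be the parity
of the number of entries which lie in the class $\gamma\in\Gamma$.

\begin{lemma}\label{count}
The function $\chi_\psi:\Gamma\to\ff$ depends only on the Witt class of
$\psi$ and is additive in $\psi$. The dimension of
$(\psi_{\Omega_H})_{\an}$ is the number of cosets of $H$ on which the sum
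of the values of $\chi_\psi$ is nonzero.
\end{lemma}

\begin{proof}
By Kummer theory, two entries lie in the same square class of $\Omega_H$ if
and only if they lie in the same coset of $H$. Since $-1$ is a square, two
such entries form a hyperbolic plane. After all these pairs are removed,
the remaining form is anisotropic by (\ref{springer}). This proves the
second assertion for any diagonalization. Applying it with $H=0$ to the
difference of two Witt equivalent diagonal forms, we see that their
functions coincide. Additivity is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
Write $\Gamma=A\times B$, where $A$ is spanned by $x_1,\dots,x_n,d$ and $B$
is spanned by $a,b$. Thus $|A|=2s$ and $|B|=4$, and $\chi_\pi$ and
$\chi_\sigma$ are the characteristic functions of the subspaces $A$ and
$B$.

By (1) and Lemma \ref{table}, the form $p$ is anisotropic over
$\Omega(\sqrt d)$. Hence the support $S$ of $\chi_p$ has $\dim p$ elements,
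and no two of them differ by $d$. Since $d\in A$, it follows that
\begin{equation}\label{half}
|S\cap(A\times\{y\})|\le s\qquad\mbox{for every } y\in B .
\end{equation}

Let $e\in\Gamma$ be the sum of the elements of $S$, and let $f$ be the
function obtained from $\chi_p$ by changing its value at $e$. If exactly
one coset of a subspace $H$ meets $S$ in an odd number of points, then this
coset is $e+H$. So, by Lemma \ref{count}, the form $p$ splits over
$\Omega_H$ if and only if $f$ has zero sum on every coset of $H$.

Let $u\in A$ and $w\in B$ be nonzero and let $H$ be their span. Both $\pi$
and $\sigma$ are hyperbolic over $\Omega_H$ by Lemma \ref{count}. Then $q$
splits over $\Omega_H$ by (\ref{witt}), and so does $p$ by (2). Therefore
$$
f(x,y)+f(x',y)+f(x,y')+f(x',y')=0
$$
for all $x,x'\in A$ and $y,y'\in B$. In other words, any two of the four
sets
$$
G_y=\{x\in A\ |\ f(x,y)=1\},\qquad y\in B,
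$$
are either equal or complementary in $A$.

These sets are not all equal. Otherwise $f$ would be invariant under the
translation by $a$, and $p$ would split over $\Omega(\sqrt a)$, whereas $q$
does not split there by Lemma \ref{table}. Hence each $G_y$ is the
complement of some $G_{y'}$. By (\ref{half}) each of the four sets has at
most $s+1$ elements, and consequently each has at least $s-1$ elements. Two
complementary sets together have $2s$ elements, so the support of $f$ has
at least $2s+2(s-1)$ elements. It differs from $S$ in one point, and we
conclude that $\dim p=|S|\ge 4s-3$.
\end{proof}

Theorem \ref{main} is now proved.

\section{Two applications}

\subsection{Orthogonal Grassmannians.}

Vishik's question has its origin in the following method of producing
summands \cite[Theorem 4.15]{Vi04}. Let $P$ and $Q$ be anisotropic quadrics
and $m\ge 0$. If, for every extension $E/F$, the form $p_E$ is isotropic
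exactly when $i_W(q_E)>m$, then $U(P)(m)$ is a summand of $M(Q)$. In
particular, $M(Q)$ has a summand whose smallest index is $m$. The converse
statement is false.

\begin{theorem}\label{grass}
Let $q$ be the form {\rm (\ref{defq})}. The motive $M(Q)$ has a summand
whose smallest index is $s-3$, but there is no form $p$ over $F$ such that,
for all $E/F$, the form $p_E$ is isotropic exactly when $i_W(q_E)>s-3$. The
variety of totally isotropic subspaces of dimension $s-2$ of $q$ is not
stably birational to a smooth quadric.
\end{theorem}

\begin{proof}
The summand is $N$, by Proposition \ref{locate}. If $p$ existed, it would
be anisotropic, and $U(P)(s-3)$ would be an indecomposable summand of
$M(Q)$ whose list contains $s-3$. By (M1) it would be isomorphic to $N$,
contrary to Theorem \ref{main}. The variety in question has a point over
$E$ if and only if $i_W(q_E)>s-3$. By the Lang--Nishimura lemma, stably
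birational smooth projective varieties have points over the same fields,
which gives the last assertion.
\end{proof}

For $n=2$ this variety is the variety of lines on an $11$-dimensional
quadric. We do not claim that $13$ is the smallest possible dimension of a
form in a counterexample.

\subsection{The Kahn--Laghribi conjecture.}

From now on $q$ denotes an arbitrary form. Let $\eta$ be a form over $F(q)$
whose Witt class comes from $F$. In \cite{KL} B.~Kahn and A.~Laghribi
conjectured that there is a form $\psi$ over $F$ such that $\psi_{F(q)}$ is
Witt equivalent to $\eta$ and
$$
\dim\psi\le 2\dim\eta .
$$
They proved this for $\dim\eta\le 3$ and every $q$, and obtained partial
results for $4\le\dim\eta\le 6$.

Our counterexample uses the exterior powers $\lambda^j$ of forms (see
\cite[\S 27]{Se}). Recall that $\lambda^j\la c_1,\dots,c_m\ra$ is the
diagonal form whose entries are the products $c_{i_1}\cdots c_{i_j}$ with
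$i_1<\dots<i_j$. The polynomial $\sum_j\lambda^j(q)\,t^j$ is multiplicative
with respect to orthogonal sums.

\begin{theorem}\label{descent}
Let $r\ge 2$ be even, $F=k(x_1,\dots,x_{2r+2})$ and
$q=\la x_1,\dots,x_{2r+2}\ra$. Write $q_{F(q)}=\la 1,-1\ra\perp q_1$ and
put $\eta=\lambda^r(q_1)$. Then $\dim\eta=\binom{2r}{r}$, the Witt class of
$\eta$ comes from $F$, and the smallest dimension of a form $\psi$ over $F$
such that $\psi_{F(q)}$ is Witt equivalent to $\eta$ is $4^r$.
\end{theorem}

\begin{proof}
The first assertion holds because $\dim q_1=2r$. The polynomial of the
hyperbolic plane, with coefficients taken in the Witt ring, is $1-t^2$.
Hence $\lambda^j(q)_{F(q)}=\lambda^j(q_1)-\lambda^{j-2}(q_1)$ in the Witt
ring of $F(q)$, where negative exterior powers are zero. It follows that
$$
\psi_0=\lambda^0(q)\perp\lambda^2(q)\perp\dots\perp\lambda^r(q)
$$
becomes Witt equivalent to $\eta$ over $F(q)$.

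Let $\Omega=\overline{k}((x_1))\dots((x_{2r+2}))$. Identify $\Gamma$ with
the set of subsets of $\{1,\dots,2r+2\}$, and let $\Gamma_0$ be the
subspace of subsets of even cardinality. The entries of $\psi_0$ are
indexed by the set $S_0\subset\Gamma_0$ of subsets of cardinality at most
$r$. Since $r$ is even, passage to the complementary subset is a bijection
between $S_0$ and $\Gamma_0\setminus S_0$. Both sets therefore have $4^r$
elements. In particular $\dim\psi_0=4^r$.

Let $\psi$ be any form over $F$ which becomes Witt equivalent to $\eta$,
and put $\theta=\psi\perp-\psi_0$. This form is hyperbolic over $F(q)$. For
$i\ne j$ the form $q$ is isotropic over $E=\Omega(\sqrt{x_ix_j})$, so
$E(q)$ is purely transcendental over $E$, and $\theta_E$ is hyperbolic. By
Lemma \ref{count} the function $\chi_\theta$ is invariant under the
translation by $\{i,j\}$. These elements span $\Gamma_0$, so $\chi_\theta$
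is constant on $\Gamma_0$. Hence the support of
$\chi_\psi=\chi_{\psi_0}+\chi_\theta$ contains either $S_0$ or
$\Gamma_0\setminus S_0$. In both cases $\dim\psi\ge 4^r$.
\end{proof}

For $r=2$ the forms $q$ and $\eta$ both have dimension $6$, and the
smallest $\psi$ has dimension $16$, whereas the conjecture predicts at most
$12$. The quotient $4^r/\binom{2r}{r}$ tends to infinity with $r$, so the
conjecture remains false if $2$ is replaced by any other constant. Our
examples do not decide the cases $\dim\eta=4$ and $\dim\eta=5$.

\end{document}
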